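# The coarse Baum–Connes conjecture fails for the universal cover of a closed aspherical 4-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge4$ we construct a closed smooth aspherical manifold whose universal cover has a non-surjective coarse assembly map. The same manifolds disprove the mod $q$ Higson conjecture of Dranishnikov, Ferry and Weinberger for every prime $q$.

## 1. Introduction

The coarse Baum–Connes conjecture [R, HR] asserts that the assembly map $\mu:KX_*(X)\to K_*(C^*X)$, where $C^*X$ is the Roe algebra, is an isomorphism. Its motivating case is the universal cover $\widetilde M$ of a closed aspherical manifold, where it implies the Novikov conjecture.

The *mod $q$ Higson conjecture* asserts that the Higson compactification $h\widetilde M$ is acyclic for Čech cohomology with coefficients in $\mathbb Z/q$. For $q=2$ it also implies the Novikov conjecture [DFW2].

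### Previous results

- Yu proved the coarse Baum–Connes conjecture for bounded geometry spaces of finite asymptotic dimension [Y2], and more generally for those that coarsely embed in Hilbert space [Y3]. There are counterexamples without bounded geometry [Y2]; see also [DFW1].
- Surjectivity fails for suitable coarse disjoint unions of expanders (Higson [H], Higson–Lafforgue–Skandalis [HLS], Willett–Yu [WY]). Rational injectivity fails for another disjoint union of finite graphs [O1].
- Groups containing expanders [Gro, Os] violate the Baum–Connes conjecture with certain coefficients [HLS]. Sapir found aspherical manifold groups of this kind [Sa]. The conjecture without coefficients was recently disproved for finitely generated groups [O2, Y4].
- Integral acyclicity of the Higson compactification is false [Ke]. Mod $q$ acyclicity holds in finite asymptotic dimension [DFW2], and the general case was left open; see [DK].

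For a group $\Gamma$, the coarse conjecture is the Baum–Connes conjecture with the particular coefficients $\ell^\infty(\Gamma,\mathcal K)$ [Y1], which these counterexamples do not cover. The difficulty is that the exotic class of an expander can vanish in a larger space. To my knowledge, no finitely generated group was known to violate the coarse conjecture, and neither was any uniformly contractible manifold of bounded geometry.

### New results

**Theorem 1.** *For every $d\ge4$ there is a closed smooth aspherical $d$-manifold $M$ with the following properties.*

**(A)** *$K_0(C^*\widetilde M)$ contains a free abelian group of rank $2^{\aleph_0}$. Since $KX_0(\widetilde M)$ is cyclic, the coarse assembly map is not surjective, even rationally.*

**(B)** *For every prime $q$, the group $\check H^2(h\widetilde M;\mathbb Z/q)$ is uncountable.*

**Theorem 2.** *The coarse assembly map also fails to be surjective for a finitely generated graphical $C'(1/6)$ group, and for a group with a finite 2-dimensional classifying space.*

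Dimension four is optimal. Fundamental groups of closed manifolds of dimension at most three have finite asymptotic dimension [MS], so both conjectures hold for aspherical manifolds of those dimensions. We make no claim about injectivity or the Novikov conjecture.

### Method

Our first step resembles the idea of Banerjee [B] that controlled filling ("connecting the dots") is needed only at infinity, and that it turns cohomology at infinity into coarse cohomology. Graphs of growing girth admit such fillings. Their covering cocycles therefore extend to growing neighbourhoods inside any group that coarsely contains them.

We call the graphs *shielded* if these neighbourhoods can be chosen with boundaries of uniformly bounded large-scale dimension. Sections 3 and 4 show that shielded expanders obstruct both conjectures in the ambient group. The two traces compared in Section 3 are those of [H, WY].

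Shielding survives amalgamation over subgroups of finite asymptotic dimension (Section 5). In Section 6 we construct a group with shielded expanders, all of whose relators lie in finitely many such subgroups. In Section 7 we apply Sapir's embedding theorem to those subgroups only, and then Davis's reflection trick.

## 2. Shielded graphs and their cocycles

Let $\Gamma$ be a group with a finite generating set and its word metric. Write $N_s(E)$ for the closed $s$-neighbourhood of $E$, and $\partial E$ for the set of points of $E$ adjacent to $\Gamma\setminus E$. The *$R$-components* of $E$ are the classes of points joined by chains in $E$ with steps of length at most $R$.

A set is **$(N,R,r)$-thin** if it is a union of $N$ sets whose $R$-components have diameter at most $r$. Subsets of thin sets are thin. The $s$-neighbourhood of an $(N,R+2s,r)$-thin set is $(N,R,r+2s)$-thin.

**Definition.** Let $Z_n$ be finite connected subgraphs of the Cayley graph, of finite girth $g_n\to\infty$. Suppose that $d_{Z_n}\le\eta\circ d_\Gamma$ for one nondecreasing function $\eta$.

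- The sequence is **shielded** if there is $N$ such that for every $R$ there is $r$ with the following property. For all large $n$, some set $U$ with $Z_n\subset U\subset N_r(Z_n)$ has $(N,R,r)$-thin boundary.
- It is **expanding** if each $Z_n$ contains a connected 4-regular subgraph $Y_n$ whose Markov operator $M_n$ has spectrum in $[-1,\theta]\cup\{1\}$, for a fixed $\theta<1$.

From here to the end of Section 4, fix a shielded expanding sequence.

Let $R_n\to\infty$ sufficiently slowly, and discard finitely many terms. We obtain numbers $r_n\ge R_n$ and sets $Z_n\subset U_n\subset N_{r_n}(Z_n)$ such that:

- $\partial U_n=B_{n,1}\cup\dots\cup B_{n,N}$, where the $R_n$-components of each $B_{n,i}$ have diameter at most $r_n$;
- the numbers $\eta_n=\eta(5r_n)$ satisfy $\eta_n<g_n/4$ and $\eta_n/g_n\to0$.

Put $\Omega_n=N_{2r_n}(Z_n)$. After left translations we may assume $d(\Omega_n,\Omega_m)\ge n+m$ for $n\ne m$. If $\Gamma$ is finitely presented, we also arrange that $Z_n$ is null-homotopic in the Cayley 2-complex outside the $n$-ball about $1$. The translating elements may be taken from any given infinite subgroup. Put
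$$U=\bigsqcup U_n,\qquad U'=(\Gamma\setminus U)\cup\partial U .$$
Then $U\cap U'=\partial U=\bigsqcup\partial U_n$, and
$$N_s(U)\cap N_s(U')\subset N_s(\partial U)\quad\text{for all }s.\tag{1}$$

### Connecting the dots

Let $\widetilde Z_n$ be the universal covering tree of $Z_n$, with free deck group $\pi_n$. For $x\in\Omega_n$, choose a nearest vertex of $Z_n$ and a lift $\tilde x\in\widetilde Z_n$ of that vertex.

A nontrivial element of $\pi_n$ moves every vertex by at least $g_n$. So for $x,y\in\Omega_n$ with $d(x,y)\le r_n$, there is a unique $c(x,y)\in\pi_n$ with
$$d(\tilde x,c(x,y)\tilde y)\le\eta_n .$$
Since $3\eta_n<g_n$,
$$c(x,y)c(y,w)=c(x,w)\quad\text{if }\operatorname{diam}\{x,y,w\}\le r_n.\tag{2}$$
On the edges of $Z_n$, the function $c$ is the cocycle of the universal covering.

### Trivializations near the boundary

Put $s_n=R_n/3$. For $x\in\Omega_n$ let
$$\psi_i(x)=\max\{0,\,1-d(x,B_{n,i})/s_n\}.$$
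Choose a base point in each $R_n$-component of $B_{n,i}$. For $x\in N_{s_n}(B_{n,i})$, choose a nearest point $x'\in B_{n,i}$, let $o$ be the base point of its component, and set $b_i(x)=c(o,x')c(x',x)$. Set $b_i=1$ elsewhere.

If $x,y\in N_{s_n}(B_{n,i})$ and $d(x,y)\le s_n$, then $x'$ and $y'$ lie in the same $R_n$-component. Hence (2) gives
$$c(x,y)=b_i(x)^{-1}b_i(y).\tag{3}$$

## 3. The Roe algebra

Let $H$ be a separable infinite-dimensional Hilbert space. For $E\subset\Gamma$, the Roe algebra $C^*E$ is the closure of the algebra of finite propagation operators on $\ell^2(E)\otimes H$ with compact matrix entries.

We may assume $\theta\ge\sqrt3/2$. Fix a rank one projection $e$ on $H$, and a continuous function $f$ with $f=0$ on $[-1,\theta]$ and $f(1)=1$. For $A\subset\mathbb N$ put
$$M_A=\bigoplus_{n\in A}M_n\otimes e,\qquad p_A=f(M_A)\in C^*U,$$
where $M_n$ is extended by zero. Then $p_A$ is a projection. Its $n$-th block has rank one for $n\in A$ and is zero otherwise.

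**Proposition 3.** *Let $A$ range over a family of infinite subsets of $\mathbb N$ with pairwise finite intersections. Then the classes $[p_A]$ are linearly independent in $K_0(C^*\Gamma)$.*

There are such families of cardinality $2^{\aleph_0}$.

*Proof.* **Step 1: twisting.** Let $E=\bigsqcup E_n$ be $U$ or $\partial U$. Let $\sigma_n$ be a unitary representation of $\pi_n$ on $\mathcal H_n$, and put
$$\mathcal D_n=\mathcal K(\ell^2(E_n)\otimes H)\otimes C^*(\sigma_n(\pi_n)).$$
For $T\in C^*E$ of finite propagation and $n$ large, define
$$\Phi_n(T)=\big(T_{xy}\otimes\sigma_n(c(x,y))\big)_{x,y\in E_n}\in\mathcal D_n .$$
By (2) and the separation of the $E_n$, this gives a $*$-homomorphism $\Phi$ from the finite propagation operators to $\prod\mathcal D_n/\bigoplus\mathcal D_n$.

Suppose there are Hilbert spaces $\mathcal H_n'$ and isometries $J_x:\mathcal H_n\to\mathcal H_n'$, for $x\in E_n$, such that for every $s$
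$$\varepsilon_n(s):=\max_{x,y\in E_n,\ d(x,y)\le s}\|J_x^*J_y-\sigma_n(c(x,y))\|\longrightarrow0.\tag{4}$$
The matrix $(T_{xy}\otimes J_x^*J_y)_{x,y\in E_n}$ is a compression of $T\otimes1$, so its norm is at most $\|T\|$. If $T$ has propagation $s$, this matrix differs from $\Phi_n(T)$ by at most $|N_s(1)|\,\|T\|\,\varepsilon_n(s)$. Thus (4) implies that $\Phi$ is contractive and extends to $C^*E$.

Lifting projections coordinatewise for large $n$ then gives a homomorphism
$$K_0(C^*E)\to\prod K_0(\mathcal D_n)\Big/\bigoplus K_0(\mathcal D_n).\tag{5}$$

**Step 2: condition (4) holds in three cases.**

*(a) $E=U$ and $\sigma_n$ is trivial.* Take $J_x=1$.

*(b) $E=U$ and $\sigma_n$ is the left regular representation.* Fix an end of $\widetilde Z_n$ and put $k=\lfloor g_n/4\rfloor$. For a vertex $v$, let $\xi_v\in\ell^2(\widetilde Z_n)$ be the normalized indicator function of the first $k$ vertices on the ray from $v$ to that end. Define
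$$J_x\delta_\alpha=\xi_{\alpha^{-1}\tilde x}\qquad(\alpha\in\pi_n).$$
For fixed $x$ these vectors have disjoint supports, so $J_x$ is an isometry.

If $\alpha\beta^{-1}=c(x,y)$, the vertices $\alpha^{-1}\tilde x$ and $\beta^{-1}\tilde y$ are within distance $\eta_n$. Then $\langle J_y\delta_\beta,J_x\delta_\alpha\rangle\in[1-\eta_n/k,1]$. Otherwise their distance is at least $g_n-\eta_n>2k$, and the inner product is zero. So $J_x^*J_y$ is $\sigma_n(c(x,y))$ times a diagonal operator within $\eta_n/k$ of the identity. This proves (4).

*(c) $E=\partial U$ and $\sigma_n$ is faithful on the full group algebra $C^*(\pi_n)$.* On $\partial U$ the vector $\psi=(\psi_1,\dots,\psi_N)$ has norm at least one. Put $\phi=\psi/\|\psi\|$ and
$$J_xv=\big(\phi_i(x)\,\sigma_n(b_i(x))v\big)_{i=1}^N .$$
By (3), $J_x^*J_y=\langle\phi(x),\phi(y)\rangle\,\sigma_n(c(x,y))$ whenever $d(x,y)\le s_n$. Each $\psi_i$ is $1/s_n$-Lipschitz, so (4) follows.

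**Step 3: two traces.** In case (a), compose (5) with the operator trace. In case (b), compose it with the operator trace tensored with the canonical trace of $C_r^*(\pi_n)$. We obtain
$$t_a,t_b:K_0(C^*U)\to\textstyle\prod\mathbb R/\bigoplus\mathbb R .$$

On $C^*(\partial U)$, the twisting homomorphisms (a) and (b) both factor through (c). Since $\pi_n$ is free, $K_0(C^*(\pi_n))$ is generated by $[1]$ [Cu]. All tracial states therefore agree on this group. Hence $t_a-t_b$ vanishes on the image of $K_0(C^*(\partial U))$.

Clearly $t_a[p_A]=[1_A]$. In case (b), for $n\in A$, the operator $\Phi_n(M_A)$ is, up to a zero summand, the Markov operator of the preimage of $Y_n$ in $\widetilde Z_n$. This preimage is a 4-regular forest, so the operator has norm $\sqrt3/2$ by Kesten's formula. Thus $\Phi(p_A)=f(\Phi(M_A))=0$, and
$$(t_a-t_b)[p_A]=[1_A].$$

**Step 4: passing to $\Gamma$.** By (1), the coarse Mayer–Vietoris theorem [HRY] gives an exact sequence
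$$K_0(C^*(\partial U))\to K_0(C^*U)\oplus K_0(C^*U')\to K_0(C^*\Gamma).$$
So a class in $K_0(C^*U)$ that vanishes in $K_0(C^*\Gamma)$ comes from $\partial U$, and is killed by $t_a-t_b$. The classes $[1_A]$ are linearly independent, and the proposition follows. ∎

## 4. The Higson corona

For $E\subset\Gamma$ let $\nu E=\overline E\setminus\Gamma$, with closure taken in $h\Gamma$.

**Proposition 4.** *If $\Gamma$ is finitely presented, then $\check H^2(\nu\Gamma;\mathbb Z/q)$ is uncountable for every prime $q$.*

*Proof.* All coefficients are $\mathbb Z/q$. First, $\nu U\cap\nu U'=\nu(\partial U)$. Indeed, if $\xi\notin\overline{\partial U}$, choose a Higson function $F$ with $F(\xi)=1$ that vanishes on $\partial U$. Then $F1_U$ is a Higson function equal to $F$ on $U$ and to $0$ on $U'$, so $\xi\notin\overline U\cap\overline{U'}$. We thus have an exact sequence
$$\check H^1(\nu U)\oplus\check H^1(\nu U')\to\check H^1(\nu(\partial U))\xrightarrow{\ \delta\ }\check H^2(\nu\Gamma).$$

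**Step 1: bundles give cocycles.** Say that an identity holds *near $E$* if, for every $s$, it holds for all but finitely many tuples of diameter at most $s$ in $N_s(E)$. This defines when a function $z:\Gamma^2\to\mathbb Z/q$ is a cocycle near $E$, and when two such functions are cohomologous near $E$.

A class in $\check H^1(\nu E)$ is represented by a principal $\mathbb Z/q$-bundle $P$ on a compact neighbourhood of $\nu E$ in $h\Gamma$. Two representatives are isomorphic on a smaller neighbourhood. The fibres are discrete, so there is a canonical parallel transport $P_x\to P_y$ for pairs close enough to the diagonal. Pairs at bounded distance approach the diagonal of $h\Gamma$ as they tend to infinity.

Choose points $e_x\in P_x$. Define $z_P(x,y)$ as the difference between $e_y$ and the transport of $e_x$, and as zero where this is undefined. Then $z_P$ is a cocycle near $E$. Its class near $E$ depends only on the class of $P$, is additive in $P$, and is compatible with restriction.

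**Step 2: choosing classes on the expanders.** Call a class in $H^1(Y_n)$ *small* if it vanishes on the subgraph spanned by some set of at least $\frac9{10}|Y_n|$ vertices. Such a class has a representative supported on the edges meeting the omitted vertices. So the number of small classes is at most
$$\sum_{j\le|Y_n|/10}\binom{|Y_n|}{j}\,q^{4|Y_n|/10}\le2^{|Y_n|/2}q^{2|Y_n|/5}<q^{|Y_n|+1}=|H^1(Y_n)|.$$
Restriction $H^1(Z_n)\to H^1(Y_n)$ is onto. Choose $\chi_n:\pi_n\to\mathbb Z/q$ whose restriction to $Y_n$ is not small.

We claim that for every $P\in\check H^1(\nu U)$, the class of $z_P$ on $Y_n$ is small for large $n$. Cover a neighbourhood of $\nu U$ by compact sets $F_1,\dots,F_k$, each having a compact neighbourhood over which $P$ is trivial. For large $n$, some $F_i$ contains at least $|Y_n|/k$ vertices of $Y_n$. By expansion there is $s$, independent of $n$, such that the $s$-neighbourhood of these vertices in $Y_n$ has at least $\frac9{10}|Y_n|$ vertices. For large $n$ this set lies in the trivializing neighbourhood, so $z_P$ is a coboundary on the subgraph it spans. This proves the claim.

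**Step 3: bundles on the boundary.** For $A\subset\mathbb N$ put $\chi_n^A=1_A(n)\chi_n$. Let $z_A=\chi_n^A\circ c$ on pairs in $\Omega_n$ where $c$ is defined, and $z_A=0$ on all other pairs. This is a cocycle near $U$.

Let $\mathbb Z/q$ act on $\mathbb C^N$ through $\zeta=e^{2\pi\sqrt{-1}/q}$. Define
$$\Psi(x)=\big(\psi_i(x)\,\zeta^{\chi_n^A(b_i(x))}\big)_{i=1}^N\qquad(x\in\Omega_n),$$
and $\Psi=0$ elsewhere. By (3), for $x\in\Omega_n$ and $d(x,y)\le s_n$,
$$\|\Psi(y)-\zeta^{z_A(x,y)}\Psi(x)\|\le\sqrt N\,d(x,y)/s_n .$$
So the induced bounded map $\Gamma\to\mathbb C^N/(\mathbb Z/q)$ extends continuously to $h\Gamma$. It has norm at least one on $\overline{\partial U}$.

Pull back the covering $\mathbb C^N\setminus0\to(\mathbb C^N\setminus0)/(\mathbb Z/q)$ to get a class $P_A\in\check H^1(\nu(\partial U))$. With $e_x=\Psi(x)$, we have $z_{P_A}=z_A$ near $\partial U$.

**Step 4: their images are distinct.** It suffices to show that $\delta P_A\ne\delta P_B$ whenever $A\setminus B$ is infinite. If not, then $P_A-P_B$ is the sum of the restrictions of classes $P\in\check H^1(\nu U)$ and $P'\in\check H^1(\nu U')$. After changing $z_{P'}$ by a coboundary,
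$$z_A-z_B-z_P=z_{P'}\quad\text{near }\partial U.$$
Define $z(x,y)$ by the left side if $x\in U$, and by the right side otherwise. By (1), $z$ is a cocycle near $\Gamma$. Its sum around all but finitely many 2-cells of the Cayley complex therefore vanishes.

By our positioning of $Z_n$, the cocycle $z$ is a coboundary on $Y_n$ for large $n$. For large $n\in A\setminus B$, it follows that $\chi_n$ and $z_P$ define the same class on $Y_n$. This contradicts Step 2. ∎

## 5. Amalgams preserve shielding

**Lemma 5.** *Let $\Gamma'=\Gamma*_CH$, where $\Gamma$, $C$ and $H$ are finitely generated and $\operatorname{asdim}C\le a<\infty$. A sequence that is shielded in $\Gamma$ is shielded in $\Gamma'$, for the union of generating sets of $\Gamma$ and $H$.*

*Proof.* Distances and neighbourhoods refer to $\Gamma'$ unless indicated. There is a nondecreasing $\kappa$ with $d\le d_\Gamma\le\kappa\circ d$ on $\Gamma$. In particular, the required function $\eta$ exists for $\Gamma'$.

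By the normal form theorem, $\Gamma'\setminus\Gamma$ is a disjoint union of *branches* indexed by the cosets $\gamma C\subset\Gamma$. Any path leaving the branch of $\gamma C$ passes through $\gamma C$.

Given an integer $R$, put $s=R+1$ and $t=s+\kappa(2s)$. For some $r$ and all large $n$, there is $U\subset\Gamma$ with $Z_n\subset U\subset N_r(Z_n)$ whose boundary $\partial_\Gamma U$ in $\Gamma$ is $(N,\kappa(R+2t),r)$-thin for $d_\Gamma$. This boundary is then $(N,R+2t,r)$-thin for $d$.

Let $U^+=N_s(U)$, and let $x\in\partial U^+$. Then $d(x,U)=s$. There are two cases.

*Case 1: $d(x,\Gamma)\le R$.* Choose $v\in\Gamma$ with $d(x,v)\le R$, and $u\in U$ with $d(x,u)=s$. Then $v\notin U$. A $\Gamma$-geodesic from $u$ to $v$ has length at most $\kappa(2s)$ and meets $\partial_\Gamma U$. So $x$ lies in $N_t(\partial_\Gamma U)$, which is $(N,R,r+2t)$-thin.

*Case 2: $d(x,\Gamma)>R$.* If $x$ is in the branch of $\gamma C$, then $x\in\gamma N_s(C)$. The set $N_s(C)$ is coarsely equivalent to $C$, so it is $(a+1,R,r')$-thin for some $r'$. Points of this case in different branches are more than $R$ apart. Hence all points of this case together form an $(a+1,R,r')$-thin set.

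So $\partial U^+$ is $(N+a+1,R,r'')$-thin and $U^+\subset N_{r''}(Z_n)$, with $r''$ independent of $n$. ∎

## 6. A small cancellation group

**Proposition 6.** *There is a graphical $C'(1/6)$ group $V$ with an aspherical presentation $\langle S\mid\bigsqcup_{j\in\mathcal J}\mathcal R_j\rangle$, where $S$ and $\mathcal J$ are finite, such that:*

1. *each $\mathcal R_j$ consists of words in a subset $S_j\subset S$, and $K_j=\langle S_j\mid\mathcal R_j\rangle$ is a recursive, aspherical, classical $C'(1/6)$ presentation;*
2. *each map $K_j\to V$ is injective;*
3. *$V$ contains a shielded expanding sequence.*

### 6.1. The graphs

Let $p$ be a large prime, and let $Y$ be the Cayley graph of $SL_2(\mathbb F_p)$ for
$$a=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\2&1\end{pmatrix}.$$
These matrices freely generate a subgroup of finite index in $SL_2(\mathbb Z)$. By Selberg's theorem the graphs $Y$ have a uniform spectral gap; see [L].

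Cut each $a$-cycle into two *arcs* of lengths $(p\pm1)/2$, coloured $1$ and $2$. Cut each $b$-cycle likewise, using colours $3$ and $4$. Arcs of the same colour are disjoint. Put $\ell=\lfloor\log_3(p/4)\rfloor$.

A reduced word in $a,b$ of length at most $\ell$ has integer entries of absolute value at most $p/4$. If it is upper unitriangular mod $p$, it is so over $\mathbb Z$. Its upper right entry is even, so by freeness the word is a power of $a$. The same argument applies to $b$. This proves:

**(∗)** *$Y$ has girth greater than $\ell$. A reduced path of length at most $\ell$ with both ends on one arc lies in that arc.*

Every element of $SL_2(\mathbb F_p)$ has the form $a^{n_1}b^{n_2}a^{n_3}b^{n_4}$. Indeed, three factors suffice if the lower left entry is nonzero, and right multiplication by a power of $b$ arranges this. So any two vertices are joined by at most eight subpaths of arcs.

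Let $\Lambda$ be the bipartite incidence graph of the vertices and arcs of $Y$. Mapping the star of each arc to that arc gives a homotopy equivalence $\Lambda\to Y$. A breadth-first spanning tree rooted at a vertex of $Y$ has fundamental cycles of length at most $34$.

These cycles give a set $\mathcal A$ of $|Y|+1\le p^3$ loops in $Y$ such that attaching discs along them makes $Y$ contractible. Each $\alpha\in\mathcal A$ has distinct *corners* $v_{\alpha,k}$, indexed by $k\in\mathbb Z/m$ with $2\le m\le17$. From $v_{\alpha,k}$ to $v_{\alpha,k+1}$ it follows a subpath of an arc. Let $\mathbf i(\alpha)$ be the sequence of colours of these arcs.

Introduce a finite set of new colours, independent of $p$:
$$\mathcal J=\{(\mathbf i,k):\ 2\le m\le17,\ \mathbf i\in\{1,2,3,4\}^{\mathbb Z/m},\ k\in\mathbb Z/m\}.$$
Enlarge $Y$ to a graph $Z=Z(p)$ as follows.

- For each vertex $v$ of $Y$ and each $j\in\mathcal J$, attach a binary tree $T(v,j)$ with root $v$, depth $\lceil3\log_2p\rceil$ and colour $j$. Assign distinct leaves of it to the elements of $\mathcal A$.
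- For each $\alpha$, add a *centre* $o_\alpha$. For each $k$, put $j=(\mathbf i(\alpha),k)$, and join $o_\alpha$ to the $\alpha$-leaf of $T(v_{\alpha,k},j)$ by a new path of length $10p$ and colour $j$. Call this path a *leg*.

Legs $k$ and $k+1$ of $\alpha$, the two tree paths leading from them to the corners, and the arc subpath between those corners form an embedded cycle. Call it a *triangle of type* $(\mathbf i(\alpha),k)$.

For $j=(\mathbf i,k)$, let $W_j\subset Z$ be the union of the edges with colours in
$$I_j=\{i_k,\ (\mathbf i,k),\ (\mathbf i,k+1)\}.$$

**Lemma 7.** *For large $p$:*

**(a)** *$Z$ has at most $p^7$ vertices, girth greater than $\ell$, and degree at most a constant $D$.*

**(b)** *Attaching discs along all triangles makes $Z$ contractible. Attaching discs along those of type $j$ makes every component of $W_j$ contractible.*

**(c)** *Triangles have length at least $20p$. Distinct triangles of the same type share at most $2p$ edges.*

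**(d)** *A reduced path of length at most $\ell$ with both ends in one component $W$ of $W_j$ lies in $W$.*

*Proof.* The size and degree bounds are immediate. A reduced path that leaves $Y$ and returns must traverse a leg. The same is true of an embedded cycle not contained in $Y$. Together with (∗), this proves (a).

After attaching discs along all triangles, collapse each tree $T(v,j)$ to its root. The result is $Y$ with subdivided discs attached along $\mathcal A$, so it is contractible.

The arcs and trees in $W_j$ form a forest. Each component of this forest meets $Y$ in one arc or one vertex. The rest of $W_j$ consists of one pair of legs for each triangle of type $j$, and both ends of such a pair lie in one component of the forest. This proves (b). Distinct triangles of type $j$ share no leg, which proves (c).

If (d) fails, some nontrivial subpath has both ends in $W$ and no edge in $W$. Each end is a centre or a vertex of $Y$, since all other vertices meet edges of only one colour. A short reduced path from a centre stays in one leg, so it could not return to $W$. Hence both ends are in $Y$, and so is the subpath. But $W\cap Y$ is one arc or one vertex, contradicting (∗). ∎

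### 6.2. The labelling

A labelling of a graph by $S$ orients each edge and assigns it a letter of $S$. It is *reduced* if the resulting map to the rose is an immersion. A *piece* is a reduced path whose label also occurs on a different path. A reduced labelling is *graphically $C'(1/6)$* if every piece in an embedded cycle has less than one sixth of the length of that cycle. The associated group has the labels of all closed paths as relators.

We use these facts about graphical $C'(1/6)$ labellings.

- **(G1)** Greendlinger's lemma (see [Gru, §2]). A nonempty cyclically reduced word representing $1$ has a cyclic subword $u$ such that $uv$ labels an embedded cycle, where $v$ is a product of at most three pieces.
- **(G2)** The labels of embedded cycles give a presentation with $\operatorname{Area}(w)\le8|w|$ [Gru]. So a finite graph defines a hyperbolic group, with a computable hyperbolicity constant.
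- **(G3)** The presentation given by free bases of the fundamental groups of the components is aspherical [Gru, Theorem 2.18].
- **(G4)** Every component embeds isometrically in the Cayley graph [GS, §2].

We shall choose primes $p_n$ inductively. Write $Z_n=Z(p_n)$, let $\ell_n$ be the corresponding value of $\ell$, and put $k_n=\lfloor\ell_n/10\rfloor$. We require $1\le k_1<k_2<\cdots$.

By Lemma 7(a), there is an integer $C$, independent of the primes, with two properties. The graph $Z_n$ has at most $C^{k_n}$ reduced paths of length $k_n$. For every $k\ge1$, each edge lies on at most $C^k$ reduced paths of length $k$. Put $L=81C^6$ and
$$S=(\{1,2,3,4\}\sqcup\mathcal J)\times\{1,\dots,2D\}\times\{1,\dots,L\}.$$
The first coordinate of the label of an edge is its colour. The second is a proper edge colouring, which makes the labelling reduced. Orientations are arbitrary.

The next lemma follows Osajda's method [Os]. We include a proof because we need its inductive form.

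**Lemma 8.** *Given any labellings of $Z_1,\dots,Z_{n-1}$, the third coordinates on $Z_n$ can be chosen so that:*

1. *for $m<n$, no reduced path of length $k_m$ in $Z_n$ has the label of a reduced path in $Z_m$;*
2. *distinct reduced paths of length $k_n$ in $Z_n$ have distinct labels.*

*Proof.* Choose the third coordinates independently and uniformly. All paths in question are embedded. A given path of length $k=k_m$ violates the first condition with probability at most $(C/L)^k$.

Consider distinct paths $e_1\dots e_k$ and $e_1'\dots e_k'$, with $k=k_n$, whose labels agree apart from third coordinates. Then $e_i\ne e_i'$ as unoriented edges for every $i$, since otherwise the proper colouring would force the paths to coincide. Equality of the labels links each of at least $k$ random variables to a different one. This imposes at least $k/2$ independent equations, so it has probability at most $L^{-k/2}$.

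Thus a bad event of length $k$ involves at most $2k$ edges and has probability at most $(C/\sqrt L)^k$. Each edge is involved in at most $C^{2k}$ such events.

Give these events weight $(4C^2)^{-k}$. The weights of all events involving one edge sum to at most $1/3$, so the product of their complements is at least $2/3$. Since
$$(C/\sqrt L)^k=(4C^2)^{-k}(2/3)^{2k},$$
the Lovász local lemma applies. ∎

Start with a large prime $p_1$, and label each graph by exhaustive search using Lemma 8. After labelling $Z_1,\dots,Z_m$, let $V_m$ be the group they define. Using (G2), compute an integer $\delta_m\ge1$ such that geodesic triangles in its Cayley graph are $\delta_m$-slim. Take $p_{m+1}$ to be the least prime with
$$k_{m+1}>k_m,\qquad \ell_{m+1}\ge m\delta_m.\tag{6}$$

At every stage, and in the full disjoint union, pieces in $Z_n$ have length less than $k_n\le\ell_n/10$. So all these labellings are graphically $C'(1/6)$. The construction is recursive.

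Let $V$ be the group defined by $\bigsqcup Z_n$. Let $\mathcal R_j$ be the set of labels of the triangles of type $j$ in all the $Z_n$. Let $S_j$ be the set of letters with colour in $I_j$.

### 6.3. Proof of Proposition 6

**Asphericity.** By Lemma 7(b), the triangle presentation complex is obtained by gluing to the rose, along each $Z_n$, a contractible complex containing $Z_n$. It is therefore homotopy equivalent to the rose with a cone attached along each $Z_n$. The same holds for the complex in (G3). So the triangle presentation is an aspherical presentation of $V$.

**Part 1.** Suppose a word occurs at two distinct oriented positions on triangles of type $j$, one of them in $Z_n$. If the two paths in $\bigsqcup Z_m$ differ, the word has length less than $k_n$. If they coincide, the triangles are distinct, and the word has length at most $2p_n$. In both cases it is shorter than one sixth of the triangle, by Lemma 7(c).

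So $\mathcal R_j$ satisfies the classical $C'(1/6)$ condition, with no proper powers and no repetitions up to conjugation and inversion. Such presentations are aspherical. The set $\mathcal R_j$ is recursive by construction.

**Part 2.** Suppose $w$ is a shortest word in $S_j^{\pm1}$ that is trivial in $V$ but not in $K_j$. It is cyclically reduced. Take $u$ and $v$ from (G1), lying on a cycle in $Z_n$. Then $|v|<3k_n<\ell_n/2$, so $|v|<|u|$.

The path labelled $u$ lies in $W_j$, because labels determine colours. By Lemma 7(d), so does the path labelled $v$. By Lemma 7(b), $uv=1$ in $K_j$. Replacing $u$ by $v^{-1}$ shortens $w$, a contradiction.

**Part 3.** By (G4), the $Z_n$ embed isometrically in the Cayley graph of $V$. They form an expanding sequence. We show that it is shielded with $N=2$.

Given an integer $R\ge1$, put
$$m=768R,\qquad\delta=\delta_m,\qquad\beta=8\delta,\qquad r=8\beta R .$$
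By (G1), a shortest word that is trivial in $V$ but not in $V_m$ contains more than half of a cycle in some $Z_k$ with $k>m$. By (6), its length exceeds $\ell_{m+1}/2\ge6r$.

Hence every geodesic quadrilateral of perimeter at most $6r$ in $V$ lifts to a geodesic quadrilateral in $V_m$. It is therefore $2\delta$-slim.

Let $\Sigma=\{x\in V:d(x,Z_n)=r\}$, which contains $\partial N_r(Z_n)$. For $x\in\Sigma$ choose a nearest vertex $\rho x\in Z_n$. We claim that
$$x,y\in\Sigma,\quad d(x,y)\le r\quad\Longrightarrow\quad d(\rho x,\rho y)\le\beta.\tag{7}$$
Consider a geodesic quadrilateral $x,\rho x,\rho y,y$ whose side $[\rho x,\rho y]$ lies in $Z_n$. Its perimeter is at most $6r$. So the midpoint of that side is within $2\delta$ of a point $w$ on another side.

The side $[x,y]$ stays at distance at least $r/2>2\delta$ from $Z_n$. By symmetry we may therefore assume $w\in[x,\rho x]$. Then $d(w,\rho x)=d(w,Z_n)\le2\delta$, so the midpoint is within $4\delta$ of $\rho x$. This proves (7).

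Next we replace $\rho$ by a slowly varying map. Take $n$ so large that $g_n>8\beta$. For $x\in\Sigma$, define a function on the metric graph $Z_n$ by
$$F_x(z)=\max\Big\{d(z,\rho y)-\frac{d(x,y)}{4R}\ :\ y\in\Sigma,\ d(x,y)\le r\Big\}.$$
By (7), every term with $d(x,y)>r/2$ is at most the term with $y=x$. Consequently
$$|F_x-F_{x'}|\le\tfrac14\quad\text{if }d(x,x')\le R.\tag{8}$$
Let $\varphi(x)$ be a point minimizing $F_x$. Since $F_x(z)\ge d(z,\rho x)$ and $F_x(\rho x)\le\beta$, we have $d(\varphi(x),\rho x)\le\beta$.

Suppose $d(x,x')\le R$. The ball of radius $2\beta$ about $\rho x$ in $Z_n$ is an isometrically embedded tree. It contains $\varphi(x)$, $\varphi(x')$, and all points $\rho y$ occurring in $F_x$ and $F_{x'}$. On this tree,
$$F_x(z)=F_x(\varphi(x))+d(z,\varphi(x)).$$
To see this, follow the geodesic from $\varphi(x)$ to $z$. By minimality, some term attaining the maximum at $\varphi(x)$ initially increases. In a tree it then continues to increase with slope one. This gives one inequality, and the other holds because $F_x$ is 1-Lipschitz.

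The same identity holds for $x'$. Adding the two identities and using (8) gives
$$2d(\varphi(x),\varphi(x'))=(F_x-F_{x'})(\varphi(x'))+(F_{x'}-F_x)(\varphi(x))\le\tfrac12 .$$

Divide $\Sigma$ into two sets according to whether $\varphi(x)$ is within $1/4$ of a vertex. Distinct vertex balls of radius $1/4$ are at distance at least $1/2$, and so are the middle halves of distinct edges. Hence $\varphi$ maps each $R$-component of either set into one such ball or one middle half. That component has diameter at most $2r+2\beta+1$.

So $\Sigma$ is $(2,R,2r+2\beta+1)$-thin for all large $n$, and $U=N_r(Z_n)$ is the required set. ∎

## 7. Finite complexes and manifolds

### A finite classifying space

We use two theorems.

- **Sapir [Sa].** Every finitely generated group with a recursive aspherical presentation embeds in a group with a finite aspherical presentation.
- **Sledd [Sl].** Every finitely generated classical $C'(1/6)$ group, finitely presented or not, has asymptotic dimension at most two.

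Embed each $K_j$ in a group $H_j$ with a finite aspherical presentation complex $Q_j$. Let $G$ be obtained from $V$ by successively amalgamating the groups $H_j$ along the subgroups $K_j$. By Sledd's theorem and Lemma 5, the sequence $(Z_n)$ is shielded in $G$.

**Lemma 9.** *$G$ has a finite 2-dimensional classifying space.*

*Proof.* Let $X$ be the presentation complex of $V$ from Proposition 6, and let $X_j\subset X$ be that of $K_j$. Choose cellular maps $X_j\to Q_j$ inducing the embeddings. Attach their mapping cylinders to $X$ along the $X_j$.

Each step glues aspherical complexes along an aspherical subcomplex that is $\pi_1$-injective on both sides. So the result is a $K(G,1)$.

Every 2-cell $\sigma$ of $X$ belongs to exactly one $X_j$. It is therefore a free face of the 3-cell $\sigma\times(0,1)$ in that mapping cylinder. Collapse all these pairs. What remains is the rose on $S$ together with the mapping cylinders of the maps $X_j^{(1)}\to Q_j$. This is a finite 2-complex. ∎

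### The reflection trick

Fix $d\ge4$. Thicken the complex of Lemma 9 to a compact smooth $d$-manifold $M_0$ with boundary, using handles of index at most two. Choose a smooth flag triangulation $\mathcal L$ of $\partial M_0$. Let $\widetilde{\mathcal L}$ be its preimage in the universal cover of $M_0$, and let $\mathcal W$ be the right-angled Coxeter group with nerve $\widetilde{\mathcal L}$.

By Davis's theorem ([D1]; [D2, §11.1]), the group
$$\Gamma=\mathcal W\rtimes G$$
acts properly and cocompactly on a contractible smooth $d$-manifold. A subgroup of finite index acts freely, with quotient a closed smooth aspherical manifold $M$. In particular, $\Gamma$ is finitely presented and quasi-isometric to $\widetilde M$.

**Lemma 10.** *The sequence $(Z_n)$ is shielded in $\Gamma$.*

*Proof.* Number the vertices of $\mathcal L$ as $v_1,\dots,v_k$. Let $\mathcal W_i$ be generated by the lifts of $v_1,\dots,v_i$, and put $\Gamma_i=\mathcal W_i\rtimes G$. Then $\Gamma_0=G$ and $\Gamma_k=\Gamma$.

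The group $G$ permutes the lifts of $v_i$ freely and transitively, and no two of them are adjacent. Choose one lift $s_i$. Let $C_i$ be generated by its finitely many neighbours among the generators of $\mathcal W_{i-1}$. Comparing presentations gives
$$\Gamma_i=\langle\Gamma_{i-1},s_i\mid s_i^2,\ [s_i,C_i]\rangle=\Gamma_{i-1}*_{C_i}(C_i\times\mathbb Z/2).$$
Each $C_i$ is a finitely generated Coxeter group, so it has finite asymptotic dimension [DJ]. Apply Lemma 5 a total of $k$ times. ∎

### Proof of Theorem 1

Roe algebra $K$-theory and the Higson corona are quasi-isometry invariants. By Lemma 10 and Proposition 3, $K_0(C^*\widetilde M)$ contains a free abelian group of rank $2^{\aleph_0}$.

Since $\widetilde M$ is uniformly contractible and has bounded geometry, $KX_0(\widetilde M)$ is its locally finite $K$-homology [HR]. By Poincaré duality this is $\mathbb Z$ for even $d$ and zero for odd $d$. This proves (A).

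Since $\widetilde M$ is a contractible manifold of dimension at least four, $H_c^2(\widetilde M;\mathbb Z/q)$ and $H_c^3(\widetilde M;\mathbb Z/q)$ vanish. Hence
$$\check H^2(h\widetilde M;\mathbb Z/q)\cong\check H^2(\nu\Gamma;\mathbb Z/q),$$
and Proposition 4 proves (B). ∎

### Proof of Theorem 2

Apply Section 2 to $\Gamma$, choosing the translating elements in $V$. Then the projections $p_A$ are supported in $V$.

Let $\Pi$ be $V$ or $G$. For a family of $2^{\aleph_0}$ sets $A$ as in Proposition 3, the classes $[p_A]$ generate a free abelian subgroup $F\le K_0(C^*\Pi)$ of rank $2^{\aleph_0}$ that injects into $K_0(C^*\Gamma)$. By naturality of assembly, $F\cap\operatorname{im}\mu_\Pi$ injects into the cyclic group $\operatorname{im}\mu_\Gamma$. So $\mu_\Pi$ is not surjective. ∎

## References

- [B] A. Banerjee, *On the computation of coarse cohomology*, arXiv:2401.02231.
- [Cu] J. Cuntz, *The K-groups for free products of C\*-algebras*, Proc. Sympos. Pure Math. 38 (1982).
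- [D1] M. Davis, *Groups generated by reflections and aspherical manifolds not covered by Euclidean space*, Ann. of Math. 117 (1983).
- [D2] M. Davis, *The Geometry and Topology of Coxeter Groups*, Princeton, 2008.
- [DFW1] A. Dranishnikov, S. Ferry, S. Weinberger, *Large Riemannian manifolds which are flexible*, Ann. of Math. 157 (2003).
- [DFW2] A. Dranishnikov, S. Ferry, S. Weinberger, *An étale approach to the Novikov conjecture*, Comm. Pure Appl. Math. 61 (2008).
- [DJ] A. Dranishnikov, T. Januszkiewicz, *Every Coxeter group acts amenably on a compact space*, Topology Proc. 24 (1999).
- [DK] A. Dranishnikov, J. Keesling, *Embedding of Higson compactification into the product of adelic solenoids*, arXiv:2205.03698.
- [Gro] M. Gromov, *Random walk in random groups*, Geom. Funct. Anal. 13 (2003).
- [Gru] D. Gruber, *Groups with graphical C(6) and C(7) small cancellation presentations*, Trans. Amer. Math. Soc. 367 (2015).
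- [GS] D. Gruber, A. Sisto, *Infinitely presented graphical small cancellation groups are acylindrically hyperbolic*, Ann. Inst. Fourier 68 (2018).
- [H] N. Higson, *Counterexamples to the coarse Baum–Connes conjecture*, preprint, 1999.
- [HLS] N. Higson, V. Lafforgue, G. Skandalis, *Counterexamples to the Baum–Connes conjecture*, Geom. Funct. Anal. 12 (2002).
- [HR] N. Higson, J. Roe, *On the coarse Baum–Connes conjecture*, London Math. Soc. Lecture Note Ser. 227 (1995).
- [HRY] N. Higson, J. Roe, G. Yu, *A coarse Mayer–Vietoris principle*, Math. Proc. Cambridge Philos. Soc. 114 (1993).
- [Ke] J. Keesling, *The one-dimensional Čech cohomology of the Higson compactification and its corona*, Topology Proc. 19 (1994).
- [L] A. Lubotzky, *Discrete Groups, Expanding Graphs and Invariant Measures*, Birkhäuser, 1994.
- [MS] J. Mackay, A. Sisto, *Embedding relatively hyperbolic groups in products of trees*, Algebr. Geom. Topol. 13 (2013).
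- [O1] OpenAI, *A counterexample to the coarse Novikov conjecture*, preprint, 2026, github.com/openai/math.
- [O2] OpenAI, *An irrational-trace counterexample to reduced Baum–Connes* and *A torsion-free counterexample to reduced Baum–Connes injectivity*, preprints, 2026, github.com/openai/math.
- [Os] D. Osajda, *Small cancellation labellings of some infinite graphs and applications*, Acta Math. 225 (2020).
- [R] J. Roe, *Coarse cohomology and index theory on complete Riemannian manifolds*, Mem. Amer. Math. Soc. 104 (1993).
- [Sa] M. Sapir, *A Higman embedding preserving asphericity*, J. Amer. Math. Soc. 27 (2014); arXiv:1103.3873.
- [Sl] L. Sledd, *Assouad–Nagata dimension of finitely generated C′(1/6) groups*, arXiv:1909.06646.
- [WY] R. Willett, G. Yu, *Higher index theory for certain expanders and Gromov monster groups I*, Adv. Math. 229 (2012).
- [Y1] G. Yu, *Baum–Connes conjecture and coarse geometry*, K-Theory 9 (1995).
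- [Y2] G. Yu, *The Novikov conjecture for groups with finite asymptotic dimension*, Ann. of Math. 147 (1998).
- [Y3] G. Yu, *The coarse Baum–Connes conjecture for spaces which admit a uniform embedding into Hilbert space*, Invent. Math. 139 (2000).
- [Y4] G. Yu, *Projections in reduced group C\*-algebras with prescribed trace values in (0,1)*, arXiv:2610.35674.
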